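# The one-loop $\mathcal N=4$ spin chain as an exactly solvable stochastic flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Frassek, Giardinà and Kurchan identified the $\mathfrak{sl}(2)$ sector of planar $\mathcal N=4$ super Yang-Mills theory with a Markov process, now called the harmonic process. They conjectured that the whole theory is a stochastic system whose fermions come from stochastic quantization. We prove this at one loop: the complete $\mathfrak{psu}(2,2|4)$ Hamiltonian generates a random unitary flow acting on differential forms.

We then solve the flow in the two basic non-equilibrium geometries. Between two reservoirs, the steady state is governed by a single random matrix, whose density we find at every size. The steady states of the symmetric exclusion process, of the harmonic process and of the full superconformal chain are all averages over this matrix. On the line, the transmission eigenvalues of the flow at any finite time form, after a change of variable, the Bessel point process. This gives the exact law of the current of the harmonic process and proves the large deviation principle predicted by fluctuating hydrodynamics. The two solutions also give the exact entanglement spectrum of a noisy quantum chain out of equilibrium.

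## 1 Introduction

### 1.1 The setting

Two exact solutions of the symmetric exclusion process (SEP) underlie much of the theory of diffusion out of equilibrium. One is the steady state between two reservoirs [1, 2]. The other is the law of the current on the line, starting from a step [3, 4]. Both rely on the fact that the generator is an integrable Heisenberg Hamiltonian.

Frassek, Giardinà and Kurchan [5] found a counterpart with unbounded occupation numbers. In their *harmonic process*, $k$ of the particles at a site jump together to a given neighbour at rate $1/k$. Its continuous version moves an amount $\alpha$ of energy with intensity $d\alpha/\alpha$. The generator is the one-loop dilatation operator of planar $\mathcal N=4$ super Yang-Mills theory (SYM), restricted to the $\mathfrak{sl}(2)$ sector. They conjectured [5, Section 6] that a stochastic interpretation exists beyond this sector, with the fermions as ghosts, and asked what its particles could be.

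We answer this question at one loop, the order considered in [5]. One random flow on the unitary group drives all sectors at once. Our main results are exact solutions of this flow in both geometries above.

### 1.2 Models and relation to previous literature

The complete one-loop Hamiltonian is due to Beisert [6], and its integrability to Beisert and Staudacher [7]. Zwiebel [8] wrote it as an integral over rotations of two sites; see also [9] for the form in spinor variables. Our stochastic representation is a short step from his formula, using the familiar identification of ghosts with differential forms [10].

For the open harmonic process, the stationary moments were computed in [11]. The stationary measure is a mixture of product measures over an ordered scalar temperature profile [12, 13, 14], and its large deviations were obtained in [13]. An integrable multispecies version was constructed in [15]. On the line, fluctuating hydrodynamics predicts the current large deviations for models of this class [16], and a large-spin approach is developed in [17]. To our knowledge, neither a finite-time formula for the current nor a proof of the prediction was available for the harmonic process.

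Acting on free fermions, our flow is a version of the quantum SEP of Bernard and Jin [18] with jumps in place of Brownian noise. The steady state of the quantum SEP is understood at large size through free probability [19, 20], and entanglement growth in noisy fermion chains is studied in [21, 22]. We know of no earlier model of this kind whose non-equilibrium entanglement spectrum has an explicit joint law at finite size or finite time.

Laguerre and Bessel kernels appear in formulas for the domain-wall partition function of the compact chain [23, 24]. There the points are integration variables. Here they are random eigenvalues of the flow, so they can be used in every sector.

### 1.3 Informal description of the main results

**(i)** The complete one-loop Hamiltonian generates a *stochastic flow* (Theorem 2.1). The particles are massless, there is one at each site, and neighbours collide elastically. The fermionic oscillators are the differentials of their coordinates, and the exterior derivative is a supercharge.

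**(ii)** With two reservoirs, the *steady state* in every sector is a mixture of Gaussian states over an $N\times N$ Hermitian matrix $0<G<1$. Its density is proportional to
$$
\frac{\det(G)^{a-1}\det(1-G)^{b-1}}{\prod_{k=1}^{N-1}|\det(G-\Pi_k)|},
$$
where $\Pi_k$ projects on the sites to the right of $k$, and $1/a$, $1/b$ are the couplings to the reservoirs (Theorem 3.1). For the massless particles, the ordered temperature profile of [12] becomes a random light-like polygon.

**(iii)** On the line, the *transmission eigenvalues at time $t$* are $e^{-k_j^2}$, where the $k_j$ form a Bessel point process (Theorem 4.1). We deduce the law of the current of the harmonic process at every time, and its full large deviation principle (Theorem 4.4).

**(iv)** For the noisy fermion chain, the *entanglement spectrum* of every interval in the steady state is an explicit determinantal process (Corollary 3.6). From a domain wall, the entanglement entropy grows like $\sqrt t$ and has bounded fluctuations.

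## 2 The superconformal spin chain as a stochastic flow

### 2.1 The complete one-loop Hamiltonian

At each site $i=1,\dots,N$ take creation operators $A_{i\alpha},B_{i\alpha}$, bosonic for $\alpha=1,2$ and fermionic for $\alpha=3,4$. They act on the vacuum in which each site carries the scalar field $Z$. A *state* is a polynomial in these operators with as many $A$'s as $B$'s at each site. Let $\mathcal P$ be the projection of all polynomials onto states.

For an $N\times N$ matrix $u$, let $\Gamma(u)$ be the substitution $A_i\mapsto\sum_ju_{ij}A_j$, $B_i\mapsto\sum_j\bar u_{ij}B_j$. Let $u_k(s,\varphi)\in U(N)$ act on the coordinates $k,k+1$ by
$$
u(s,\varphi)=\begin{pmatrix}\sqrt{1-s}&-\sqrt s\,e^{-i\varphi}\\ \sqrt s\,e^{i\varphi}&\sqrt{1-s}\end{pmatrix},\qquad 0<s<1 .
$$
The Hamiltonian of [6], in the integral form of [8], is $\mathcal H=\sum_k\mathcal H_{k,k+1}$, summed over the bonds of a ring or a segment, with
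$$
\mathcal H_{k,k+1}=\int_0^1\frac{ds}{s}\Big(1-\mathcal P\,\Gamma(u_k(s,0))\Big).\tag{2.1}
$$

To compare with [6], suppose the two sites carry $n$ oscillators, of which $n_{12}$ move right and $n_{21}$ move left. If none moves, (2.1) gives the harmonic number $h(n/2)$. Otherwise it gives the coefficient $(-1)^{1+n_{12}}\mathrm B\big(\frac{n_{12}+n_{21}}2,1+\frac{n-n_{12}-n_{21}}2\big)$ of the harmonic action, where $\mathrm B$ is the Beta function. The rotation is real and has determinant one, so (2.1) is the same whether fermions are counted from $Z$ or from the empty state.

### 2.2 The flow and its ghosts

Attach a spinor $\lambda_i\in\mathbb C^2$ to each site and identify
$$
A_{i\alpha}=\lambda_{i\alpha},\qquad B_{i\alpha}=\bar\lambda_{i\alpha},\qquad A_{i,\alpha+2}=d\lambda_{i\alpha},\qquad B_{i,\alpha+2}=d\bar\lambda_{i\alpha},\qquad \alpha=1,2 .
$$
States are then the polynomial differential forms that are invariant under a change of phase of each $\lambda_i$. The operator $\Gamma(u)$ is the pull-back by $\lambda\mapsto u\lambda$. The exterior derivative $d$ turns bosonic oscillators into fermionic ones, and is a sum of four supercharges of $\mathfrak{psu}(2,2|4)$.

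On each bond take an independent Poisson process of marks $(s,\varphi)$, with intensity per unit time
$$
d\kappa=\frac{ds}{s}\,\frac{d\varphi}{2\pi}.
$$
Let $U(t)$ be the time-ordered product of the matrices $u_k(s,\varphi)$ up to time $t$. It converges almost surely, because $\|u-1\|\le2\sqrt s$ and $\int\sqrt s\,d\kappa<\infty$.

**Theorem 2.1.** *On all states of the $\mathfrak{psu}(2,2|4)$ chain,*
$$
e^{-t\mathcal H}=\mathbb E\,\Gamma(U(t)).\tag{2.2}
$$
*On forms of degree zero, $-\mathcal H$ is the generator of the Markov process $p_i(t)=\lambda_i(t)\lambda_i(t)^*$, where $\lambda(t)=U(t)\lambda(0)$. Moreover $\mathcal H=d\mathcal Q+\mathcal Qd$ for an operator $\mathcal Q$ on states that lowers the form degree by one.*

*Proof.* We have $u(s,\varphi)=\operatorname{diag}(1,e^{i\varphi})\,u(s,0)\operatorname{diag}(1,e^{-i\varphi})$. A state is invariant under phases, and the rotation preserves the total charge of the two sites. Averaging over $\varphi$ therefore implements $\mathcal P$, so that on states
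$$
\mathcal H_{k,k+1}=\int(1-\Gamma(u_k))\,d\kappa .\tag{2.3}
$$
Forms of bounded polynomial degree make up a finite-dimensional invariant space. If only marks with $s>\epsilon$ are kept, (2.2) is the formula for the mean of a compound Poisson product. Bounded convergence removes the cutoff. The law of $U(t)$ is invariant under conjugation by diagonal unitaries, so the process modulo phases, which is $p(t)$, is Markov.

Finally, write $u_k=e^{\theta J}$ with $s=\sin^2\theta$ and $J=J(k,\varphi)$. Let $\iota$ be contraction with the vector field $J\lambda$. Cartan's formula gives $1-\Gamma(u_k)=dq+qd$, where $q=-\int_0^\theta\Gamma(e^{\theta'J})\,\iota\,d\theta'=O(\sqrt s)$. Put $\mathcal Q=\sum_k\int q\,d\kappa$. Conjugation by phases only shifts $\varphi$, so $\mathcal Q$ preserves states. ∎

The forms of degree zero are the fields $Z$ with arbitrary covariant derivatives. Every other field, including the remaining scalars and the field strength, contains ghosts.

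### 2.3 The particle picture

The matrix $p_i$ is non-negative with determinant zero, so it is a future light-like four-momentum. A jump conserves $p_k+p_{k+1}$. In the centre-of-mass frame the two spinors are orthogonal and of equal length, and the deflection angle $\vartheta$ satisfies $s=\sin^2(\vartheta/2)$. Neighbours thus scatter into the solid angle $d\Omega$ at rate $d\Omega/(4\pi\sin^2(\vartheta/2))$. Since $\kappa$ is invariant under $u\mapsto u^{-1}$, independent identically distributed Gaussian spinors give reversible measures.

The following identity will be used throughout.

**Lemma 2.2.** *Let $Y$ be a Hermitian $2\times2$ matrix with eigenvalues $y_-\le y_+$, and put $y=Y_{11}$. For $F\in C^1[y_-,y_+]$,*
$$
\int\big[F((uYu^*)_{11})-F(y)\big]\,d\kappa=\int_{y_-}^{y_+}\frac{F(y')-F(y)}{|y'-y|}\,dy' .
$$

*Proof.* After subtracting $y_-$ we may assume that $Y\ge0$ has rank at most one. Call its diagonal entries $x_1,x_2$. Both sides are continuous in the $C^1$ norm, so it suffices to take $F(y)=y^m$. The average of $(uYu^*)_{11}^m$ over $\varphi$ is $\sum_j\binom mj^2((1-s)x_1)^{m-j}(sx_2)^j$. Both sides then equal $-h(m)x_1^m+\sum_{j\ge1}\frac1j\binom mjx_1^{m-j}x_2^j$. ∎

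For spinors with a single non-zero component, the lemma says that $x_i=|\lambda_i|^2$ is the energy process of [5, Section 2.3]. As shown there, its generator acts on the monomials $\prod_ix_i^{m_i}/m_i!$ by the jump rates of the harmonic process.

### 2.4 Reservoirs and the matrix process

Fix $a,b>0$ and non-negative Hermitian $2\times2$ matrices $\Theta_L,\Theta_R$. On the segment we add the jumps
$$
\lambda_1\mapsto\sqrt{1-s}\,\lambda_1+\sqrt s\,\eta_L,\qquad \lambda_N\mapsto\sqrt{1-s}\,\lambda_N+\sqrt s\,\eta_R,
$$
with intensities $(1-s)^{a-1}ds/s$ and $(1-s)^{b-1}ds/s$. At each jump, $\eta_{L}$ or $\eta_R$ is a fresh centred complex Gaussian spinor with covariance $\Theta_L$ or $\Theta_R$. For $a=b=1$ and one component, Lemma 2.2 shows that these are the integrable reservoirs of [5].

For a Hermitian $N\times N$ matrix $0\le G\le1$, let $\nu_G$ be the centred complex Gaussian law with
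$$
\mathbb E\,\lambda_i\lambda_j^*=(1-G)_{ij}\,\Theta_L+G_{ij}\,\Theta_R .
$$
Let $D_j$ be the diagonal matrix that multiplies coordinate $j$ by $\sqrt{1-s}$. The left, bulk and right jumps map $\nu_G$ to a law of the same form, with
$$
G\mapsto D_1GD_1,\qquad G\mapsto u_kGu_k^*,\qquad 1-G\mapsto D_N(1-G)D_N .\tag{2.4}
$$
We call (2.4) the *matrix process* and write its generator as $\mathcal L=\mathcal L_L+\sum_k\mathcal L_k+\mathcal L_R$. It does not depend on $\Theta_L,\Theta_R$. The state space is compact and $\mathcal L$ preserves polynomials of bounded degree. Hence a law is invariant if and only if $\mathbb E\,\mathcal Lf=0$ for all polynomials $f$.

Let $M(t)$ be the time-ordered product of all the matrices $u_k,D_1,D_N$. It is a contraction. The diagonal of $\mathbb E\,MM^*$ solves the discrete heat equation with killing rates $1/a$ and $1/b$ at the two ends, so
$$
\mathbb E\operatorname{tr}M(t)M(t)^*\to0 .\tag{2.5}
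$$
Two copies driven by the same jumps differ by $M(t)(\lambda-\lambda')$, respectively $M(t)(G-G')M(t)^*$. For either process, an invariant law is therefore unique and attracts every initial condition.

The matrix process also describes a *noisy fermion chain*. Let $u_k$ act on free fermions by second quantization. At a reservoir jump, apply the same rotation to the end site and a fresh mode of mean occupation $\rho_L$ or $\rho_R$, then discard that mode. Gaussian states remain Gaussian, and their one-particle density matrix $\rho_L(1-G)+\rho_RG$ evolves by (2.4).

## 3 The non-equilibrium steady state

In this section we determine the invariant law of the matrix process. The result is stated in Section 3.1 and proved in Section 3.2. The remaining subsections give its consequences.

### 3.1 The stationary matrix

Let $\Pi_k$ be the diagonal projection on the sites $k+1,\dots,N$, and put $dG=\prod_idG_{ii}\prod_{i>j}d^2G_{ij}$.

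**Theorem 3.1.** *For all $N\ge1$ and $a,b>0$, the unique invariant law of the matrix process is*
$$
\mu_N^{a,b}(dG)=\frac1{\mathcal Z}\,\frac{\det(G)^{a-1}\det(1-G)^{b-1}}{\prod_{k=1}^{N-1}|\det(G-\Pi_k)|}\,1_{\{0<G<1\}}\,dG,\qquad 
\mathcal Z=\frac{\pi^{N(N-1)/2}\,\Gamma(a)^N\Gamma(b)^N}{\prod_{j=0}^{N-1}\Gamma(a+b+j)} .\tag{3.1}
$$

Put $X=G(1-G)^{-1}$. Let $\Delta_k(X)$ be its leading $k\times k$ minor, with $\Delta_0=1$, and let $\xi_k=\Delta_k/\Delta_{k-1}$. The matrix $(1-G)^{-1}(G-\Pi_k)=X(1-\Pi_k)-\Pi_k$ is block triangular, so
$$
|\det(G-\Pi_k)|=\det(1-G)\,\Delta_k(X).\tag{3.2}
$$
The next lemma is proved in Appendix A.1, without using the dynamics.

**Lemma 3.2.** *(a) Let $W_a,W_b$ be independent lower triangular matrices with independent entries. The entries below the diagonal are standard complex Gaussians. The diagonal entries are square roots of $\mathrm{Gamma}(a)$, respectively $\mathrm{Gamma}(b)$, variables. If $W=W_b^{-1}W_a$ and $X=WW^*$, then $G=X(1+X)^{-1}$ has law $\mu_N^{a,b}$. In particular (3.1) is a probability measure.*

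*(b) Under $\mu_N^{a,b}$, the submatrix obtained by deleting the first $l$ and the last $r$ sites has law $\mu_{N-l-r}^{a+l,\,b+r}$.*

### 3.2 Proof of stationarity

Let $\psi$ be the digamma function and put $c=\psi(a)-\psi(b)$. We show that under $\mu_N^{a,b}$, for every polynomial $f$,
$$
\mathbb E\,\mathcal L_kf=\mathbb E\big[f\,(\log\xi_k-\log\xi_{k+1})\big],\tag{3.3}
$$
$$
\mathbb E\,\mathcal L_Lf=\mathbb E\big[f\,(c-\log\xi_1)\big],\qquad \mathbb E\,\mathcal L_Rf=\mathbb E\big[f\,(\log\xi_N-c)\big].\tag{3.4}
$$
The sum telescopes to zero, as in the matrix ansatz of [1]. By Section 2.4 this proves the theorem.

All these expectations are finite. Indeed $\xi_k$ lies between the extreme eigenvalues of $X$, so $|\log\xi_k|\le-\log\det G-\log\det(1-G)$. This bound is integrable, because (3.1) still has finite mass when $a$ and $b$ are slightly decreased.

#### 3.2.1 The bulk

Let $\varrho$ be the density in (3.1). Conjugation by $u_k$ preserves $\det G$, $\det(1-G)$ and every $\Delta_l(X)$ with $l\ne k$. Let $Y$ be the $2\times2$ Schur complement of the leading $(k-1)$-block in the leading $(k+1)$-block of $X$. It transforms as $Y\mapsto uYu^*$, and
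$$
Y_{11}=\xi_k,\qquad \det Y=\xi_k\xi_{k+1}.
$$
By (3.2), $\varrho$ equals $1/Y_{11}$ times an invariant factor. Lemma 2.2 with $F(y)=1/y$ gives
$$
\mathcal L_k\varrho=\varrho\,\Big(\log\frac{y}{y_-}-\log\frac{y_+}{y}\Big)=\varrho\,\log\frac{\xi_k}{\xi_{k+1}} .
$$

Consider the orbits of the group $U(2)$ acting on the sites $k,k+1$. Each orbit in $\{0<G<1\}$ is compact, and $\varrho$ is smooth on it. The operator $\mathcal L_k$ is symmetric for the invariant measure of the orbit, so $\varrho\,\mathcal L_kf$ and $f\,\mathcal L_k\varrho$ have the same orbit averages. Integrating against $dG$ proves (3.3).

#### 3.2.2 The boundaries

Write
$$
G=\begin{pmatrix}g&\sqrt g\,w^*\\ \sqrt g\,w&G'\end{pmatrix},\qquad dG=g^{N-1}\,dg\,dw\,dG' .
$$
A left jump multiplies $g$ by $1-s$ and fixes $(w,G')$. For fixed $(w,G')$, the condition $G>0$ does not involve $g$. Moreover $\det G$ and the $N-1$ determinants $\det(G-\Pi_k)$ are all proportional to $g$, while
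$$
\det(1-G)=(1-z)\det(1-G'),\qquad z=g\,\big(1+w^*(1-G')^{-1}w\big).
$$
Given $(w,G')$, the variable $z$ therefore has the $\mathrm{Beta}(a,b)$ law. Also $1+\xi_1=((1-G)^{-1})_{11}=1/(1-z)$, that is, $\xi_1=z/(1-z)$.

For fixed $(w,G')$, a polynomial in $G$ is a combination of powers $z^m$ with $2m\in\mathbb N_0$. For these,
$$
\mathcal L_Lz^m=\big(\psi(a)-\psi(a+m)\big)z^m,\qquad \mathbb E\Big[z^m\log\frac z{1-z}\Big]=\big(\psi(a+m)-\psi(b)\big)\,\mathbb Ez^m .
$$
This proves the first identity in (3.4).

Now replace $G$ by $1-G$ and reverse the order of the sites. This exchanges the two reservoirs, maps $\mu_N^{a,b}$ to $\mu_N^{b,a}$, and replaces $\xi_1$ by $(X^{-1})_{NN}=1/\xi_N$. The second identity follows. ∎

### 3.3 One matrix for all sectors

We first extend the reservoirs to the full chain. For a $4\times4$ matrix $\Theta$ with two diagonal $2\times2$ blocks, put $S_{ij}(\Theta)=\sum_{\alpha,\beta}\Theta_{\alpha\beta}A_{i\alpha}B_{j\beta}$. Let $n_i$ be half the number of oscillators at site $i$. Given two such matrices $\Theta_L,\Theta_R$, define on formal series of states
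$$
\mathcal H_L=e^{S_{11}(\Theta_L)}\big(\psi(a+n_1)-\psi(a)\big)e^{-S_{11}(\Theta_L)},
$$
and define $\mathcal H_R$ in the same way with $N,b,\Theta_R$. In the $\mathfrak{sl}(2)$ sector with $a=b=1$, these are the boundary terms in the triangular form of [5, Section 4.2.2].

**Corollary 3.3.** *Let $G$ have law $\mu_N^{a,b}$.*

*(a) The steady state of the spinor process is the mixture $\mathbb E\,\nu_G$.*

*(b) Consider the SEP with hopping rate one, whose end sites are resampled at rates $1/a$ and $1/b$ with densities $\rho_L$ and $\rho_R$. Its steady state is the mixture of the determinantal processes with kernels $C=\rho_L(1-G)+\rho_RG$.*

*(c) The kernel of $\mathcal H_L+\mathcal H+\mathcal H_R$ is spanned by $\mathbb E|G\rangle$, where*
$$
|G\rangle=\exp\sum_{i,j}\Big((1-G)_{ij}S_{ij}(\Theta_L)+G_{ij}S_{ij}(\Theta_R)\Big).
$$

*Proof.* Part (a) follows from Section 2.4.

For (b), let $f_I=\det C_I$ be the principal minor on a set $I$ of sites. If $I$ contains exactly one of $k,k+1$, a bulk jump averaged over $\varphi$ maps $f_I$ to $(1-s)f_I+sf_{I'}$, where $I'$ has $k$ and $k+1$ exchanged. Otherwise it fixes $f_I$. If $1\in I$, a left jump maps $f_I$ to $(1-s)f_I+s\rho_Lf_{I\setminus\{1\}}$, and similarly on the right. Integrating over $s$, we find that $\mathcal L$ acts on the $f_I$ as the SEP generator acts on products of occupation variables. The mixture is therefore stationary.

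For (c), we have $\Gamma(u)|G\rangle=|u^TG\bar u\rangle$, and $\kappa$ is invariant under transposition. Also
$$
e^{S_{11}(\Theta_L)}(1-s)^{n_1}e^{-S_{11}(\Theta_L)}|G\rangle=|D_1GD_1\rangle ,
$$
and similarly on the right. So the Hamiltonian, with its bulk written as in (2.3), acts on $|G\rangle$ as $-\mathcal L$. Thus it annihilates $\mathbb E|G\rangle$. This vector is a series of states, because $\mu_N^{a,b}$ is invariant under conjugation by phases.

The part of lowest polynomial degree of any zero mode is fixed by $\mathbb E\,\Gamma(M(t))$. By (2.5) it is a constant, so the kernel has dimension one. ∎

### 3.4 The hidden temperature is a light-like polygon

Take $a=b=1$. Let $v_1,\dots,v_{N+1}$ be the columns of a Haar unitary matrix of size $N+1$. Put $P_i=\sum_{j\le i}v_jv_j^*$, so that $P_0=0$ and $P_{N+1}=1$.

**Proposition 3.4.** *For all vectors $k_1,\dots,k_N\in\mathbb C^{N+1}$,*
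$$
\mathbb E\exp\Big(-\sum_{i,j}G_{ij}\,k_i^*k_j\Big)=\mathbb E\exp\Big(-\sum_ik_i^*P_ik_i\Big).\tag{3.5}
$$

*Proof.* On the exponential on the left, $\mathcal L$ acts as an operator $\widetilde{\mathcal L}$ in the variable $k$. Its jumps replace $F(k)$ by $F(D_1k)$, $F(u_i^*k)$ and $e^{-s|k_N|^2}F(D_Nk)$. So the left side is a real-analytic solution of $\widetilde{\mathcal L}F=0$ with $F(0)=1$.

Such a solution is unique. The lowest homogeneous part $F_0$ of a difference of two solutions has positive degree and solves the equation without the factor $e^{-s|k_N|^2}$. Hence $F_0(k)=\mathbb EF_0(M(t)k)$, which tends to zero by (2.5).

It remains to show that the right side is a solution. We adapt the one-site argument of [14]. Put $t_i=k_i^*P_ik_i$ and $t_i^\pm=k_i^*P_{i\pm1}k_i$. Under a rotation of $(k_i,k_{i+1})$, the sum $t_i+t_{i+1}$ equals an invariant minus $|v_{i+1}^*k_i|^2$. By Lemma 2.2, it increases by $\alpha\in(0,t_i^+-t_i)$ or decreases by $\alpha\in(0,t_{i+1}-t_{i+1}^-)$, with intensity $d\alpha/\alpha$. The reservoirs supply the decrease at site $1$ and the increase at site $N$. Therefore
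$$
\widetilde{\mathcal L}\prod_je^{-t_j}=\sum_i\Big(\prod_{j\ne i}e^{-t_j}\Big)\int_{t_i^-}^{t_i^+}\frac{e^{-t}-e^{-t_i}}{|t-t_i|}\,dt .
$$
Given all $P_j$ with $j\ne i$, the vector $v_i$ is uniform on the unit sphere of a two-dimensional complex space. So $t_i$ is uniform on $[t_i^-,t_i^+]$, and the $i$-th term has mean zero by antisymmetry in $(t,t_i)$. ∎

Suppose that $\delta\Theta=\Theta_R-\Theta_L$ is positive definite, that is, future time-like. Apply (3.5) to the characteristic function of $\mathbb E\,\nu_G$, regarding $\mathbb C^2$ as a subspace of $\mathbb C^{N+1}$. It shows that the steady state is a mixture of *independent* Gaussian spinors with covariances
$$
\Theta_i=\Theta_L+\delta\Theta^{1/2}\,[P_i]\,\delta\Theta^{1/2},\tag{3.6}
$$
where $[P]$ is the upper left $2\times2$ block of $P$. The increments have rank one, so $(\Theta_i)$ is a light-like polygon from $\Theta_L$ to $\Theta_R$. With one component we recover the ordered uniform variables of [12]. The following free energy is derived from (3.6) in Appendix A.2.

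**Corollary 3.5.** *Let $a=b=1$ and $\delta\Theta>0$. Let $H(x)<\Theta_R^{-1}$ be a continuous Hermitian $2\times2$ matrix function on $[0,1]$. In the steady state,*
$$
\lim_{N\to\infty}\frac1N\log\mathbb E\,e^{\sum_i\operatorname{tr}H(i/N)p_i}=\sup_\Theta\int_0^1\log\frac{\det\Theta'(x)}{\det(\delta\Theta)\,\det(1-H(x)\Theta(x))}\,dx .
$$
*The supremum is over absolutely continuous paths from $\Theta_L$ to $\Theta_R$ with $\Theta'>0$ almost everywhere.*

### 3.5 The entanglement spectrum

In the fermion chain with $\rho_L=0$ and $\rho_R=1$, the reduced state of an interval is the Gaussian state given by the corresponding block of $G$. Write the eigenvalues of this block as $g_j=1/(1+e^{-\varepsilon_j})$. Up to sign, the $\varepsilon_j$ are the one-particle entanglement energies.

Let $V(x)=\prod_{i<j}(x_i-x_j)$. For a positive $n\times n$ matrix $X$ with eigenvalues $e^{\varepsilon_j}$, the Gelfand-Naimark formula [25] reads
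$$
\int_{U(n)}\prod_{k=1}^n\xi_k(vXv^*)^{z_k-(n-k)}\,dv=\Big(\prod_{j<n}j!\Big)\frac{\det(e^{\varepsilon_iz_j})}{V(z)\,V(e^\varepsilon)} .
$$
Letting $z\to0$ gives
$$
\int_{U(n)}\frac{dv}{\prod_{k<n}\Delta_k(vXv^*)}=\frac{V(\varepsilon)}{V(e^\varepsilon)} .\tag{3.7}
$$

**Corollary 3.6.** *Consider an interval of $n$ sites, with $l$ sites to its left and $r$ to its right. In the steady state the $\varepsilon_j$ form a determinantal process, with joint density proportional to*
$$
\prod_{i<j}(\varepsilon_i-\varepsilon_j)(g_i-g_j)\ \prod_jg_j^{\,a+l}(1-g_j)^{b+r}.\tag{3.8}
$$
*For the whole chain with $a=b=1$, the mean density of the $\varepsilon_j$, divided by $N$, tends to $1/(\varepsilon^2+\pi^2)$. Near each fixed $\varepsilon$, the rescaled correlation functions converge to those of the sine process.*

*Proof.* Use Lemma 3.2(b) and (3.2). Diagonalizing the block gives the Jacobian $V(g)^2$, and the integral over eigenvectors is (3.7). Formula (3.8) follows because $V(e^\varepsilon)=V(g)\prod_j(1-g_j)^{1-n}$ and $dg=g(1-g)\,d\varepsilon$. The kernel and its limit are computed in Appendix A.3. ∎

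The limiting Cauchy density agrees with the one found for the quantum SEP in [20]. A related ensemble on the half-line arises from a single triangular Gaussian matrix [26].

## 4 Exact solution at finite time

We now remove the reservoirs and study transport across one bond. We state the result in Section 4.1, prove it in Section 4.2 and apply it in Section 4.3.

### 4.1 Transmission eigenvalues

Label the sites of a segment by $-N+1,\dots,N$. The *transmission eigenvalues* $T_1\ge T_2\ge\dots$ of a unitary matrix $U$ are the squared singular values of its block $\tau=(U_{ji})_{j\ge1,\,i\le0}$. We complete the sequence with zeros.

**Theorem 4.1.** *Fix $t>0$. As $N\to\infty$, the sequence $(\sqrt{T_j})$ of $U(t)$ converges in law in $\ell^2$. In the limit $T_j=e^{-k_j^2}$, where $\{k_j\}$ is the determinantal point process on $(0,\infty)$ with the Bessel kernel*
$$
K_t(k,k')=\sqrt{kk'}\int_0^{2\sqrt t}J_0(kr)J_0(k'r)\,r\,dr .\tag{4.1}
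$$

### 4.2 Proof of the Bessel law

#### 4.2.1 A solvable circuit

Fix $n\ge1$ and $\gamma>0$. Consider a circuit on $\mathbb Z$ with layers $l=1,\dots,2n-1$. Layer $l$ applies a gate $u_k(s,\varphi)$ on every bond $(k,k+1)$ with $k\equiv l-1\pmod 2$. The gates are independent, $\varphi$ is uniform, and $s$ has density $\gamma s^{\gamma-1}$.

**Proposition 4.2.** *The circuit has $n$ non-zero transmission eigenvalues. The variables $y_j=-\log T_j$ form the Laguerre unitary ensemble, with density proportional to $V(y)^2e^{-\gamma\sum_jy_j}$ on $(0,\infty)^n$.*

The proof uses the change of variables behind the Gindikin-Karpelevich formula, cf. [27], which we derive in the case needed.

*Proof.* **Reduction to a diamond.** Gates with $|k|>l-1$ can be commuted to the beginning of the circuit. The remaining gates with $|k|>2n-1-l$ can be commuted to the end. None of these acts on the central bond, so deleting them does not change the $T_j$.

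What is left is a diamond of $n^2$ gates on $2n$ sites, which we relabel $1,\dots,2n$. Draw each gate as a crossing of two wires. The $i$-th wire to the left of the centre crosses the $j$-th wire to the right exactly once, in layer $i+j-1$. Call the parameter of this gate $s_{ij}$. The diamond is symmetric under time reversal, so we may multiply its gates from left to right in the order of the layers.

We may also replace each gate by
$$
\tilde u(\eta)=\sqrt s\begin{pmatrix}\eta&-1\\1&\bar\eta\end{pmatrix},\qquad s=\frac1{1+|\eta|^2},
$$
where $\eta\in\mathbb C$ has density $\frac\gamma\pi s^{\gamma+1}$. Indeed, after right multiplication by an independent uniform diagonal unitary, the two gates have the same law. This law is invariant under diagonal unitaries on both sides. By induction from the last gate, the same holds for the two products. Diagonal factors do not affect the $T_j$.

**Change of variables.** Let $\sigma(\zeta)=\begin{pmatrix}\zeta&-1\\1&0\end{pmatrix}$. Let $\mathsf g$ be the same diamond product, with gates $\sigma(\zeta_{ij})$. Write $\sigma(\zeta)=\begin{pmatrix}1&\zeta\\0&1\end{pmatrix}\sigma(0)$ and move all the signed permutations $\sigma(0)$ to the right. Each left wire meets each right wire once, so
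$$
\mathsf g=\begin{pmatrix}\Xi&(-1)^n\\1&0\end{pmatrix}
$$
in $n\times n$ blocks, where the entries of $\Xi$ are the $\zeta_{ij}$ up to sign.

We factor $\mathsf g=UR$ one gate at a time, with $U$ unitary and $R$ upper triangular with positive diagonal. The step is
$$
\begin{pmatrix}p&r\\0&q\end{pmatrix}\sigma(\zeta)=\tilde u(\eta)\begin{pmatrix}q/\sqrt s&*\\0&p\sqrt s\end{pmatrix},\qquad \eta=\frac{p\zeta+r}q .
$$
Thus $U$ is the diamond with gates $\tilde u(\eta_{ij})$, and the diagonal entries of the triangular factor travel along the wires. Just before the crossing $(i,j)$ we have $p^2=\prod_{j'<j}s_{ij'}$ and $q^{-2}=\prod_{i'<i}s_{i'j}$.

The map $\zeta\mapsto\eta$ is a triangular bijection, with $d^2\eta=(p/q)^2d^2\zeta$ at each step. When the $\eta_{ij}$ have the law above, $\Xi$ therefore has density proportional to
$$
\prod_{i,j}s_{ij}^{\,\gamma+1+(n-i)+(n-j)} .\tag{4.2}
$$

**Singular values.** At the end, the $j$-th diagonal entry of $R$ has square $\prod_is_{ij}^{-1}$. The $i$-th diagonal entry from the bottom has square $\prod_js_{ij}$.

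Now $R^*R=\mathsf g^*\mathsf g$ has upper left block $1+\Xi^*\Xi$, and its inverse has lower right block $1+\Xi\Xi^*$. Writing $\Delta_i'$ for the trailing $i\times i$ minor, we obtain
$$
\Delta_j(1+\Xi^*\Xi)=\prod_{j'\le j}\prod_is_{ij'}^{-1},\qquad \Delta'_i(1+\Xi\Xi^*)=\prod_{i'\le i}\prod_js_{i'j}^{-1}.
$$
So (4.2) equals
$$
\frac{\det(1+\Xi^*\Xi)^{-\gamma-1}}{\prod_{j<n}\Delta_j(1+\Xi^*\Xi)\ \prod_{i<n}\Delta'_i(1+\Xi\Xi^*)} .
$$

The lower left block of $U$ is the inverse of the upper left block of $R$. Hence the $e^{y_j}$ are the eigenvalues of $1+\Xi^*\Xi$. In the singular value decomposition of $\Xi$, Lebesgue measure is proportional to $V(e^y)^2\prod_je^{y_j}dy_j$ times two Haar measures. By (3.7), each Haar integral contributes $V(y)/V(e^y)$. What remains is $V(y)^2e^{-\gamma\sum_j y_j}dy$. ∎

#### 4.2.2 The limit of continuous time

Put $\gamma=t/n$, with $n\ge t$. Let $\tau_n$ be the transmission block of the circuit. Let $\tau_{n,N}$ be the block obtained by keeping only the gates inside the segment $\{-N+1,\dots,N\}$.

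In any finite-dimensional representation of $U(2N)$, the mean of a gate is $1+\gamma\int(u_k-1)\,d\kappa+o(\gamma)$. By the Lie product formula and the Peter-Weyl theorem, the restricted circuit converges in law to $U(t)$ as $n\to\infty$, for fixed $N$.

To compare $\tau_n$ and $\tau_{n,N}$, expand their entries as sums over paths through the gates. Two different paths from the same site have orthogonal amplitudes, because of the phase of the gate where they first separate. The mean squared amplitudes are the path probabilities of a random walk. Its number of hops is stochastically dominated by a $\mathrm{Binomial}(2n,t/n)$ variable $\mathsf m$.

Paths that stay strictly inside the segment have the same amplitude in both circuits. Any other path from $i\le0$ to the right half has at least $\max(1-i,N)$ hops. Therefore
$$
\mathbb E\|\tau_n-\tau_{n,N}\|_{HS}^2\le4\,\mathbb E[\mathsf m;\,\mathsf m\ge N]\le\frac{4(2t+4t^2)}N ,
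$$
uniformly in $n$. The sequence of singular values is a $1$-Lipschitz map from Hilbert-Schmidt operators to $\ell^2$. It follows that the singular values of $\tau_n$ as $n\to\infty$, and those of the block of $U(t)$ as $N\to\infty$, converge in law in $\ell^2$ to the same limit.

It remains to identify this limit. The Laguerre ensemble of Proposition 4.2 has kernel
$$
\frac tn\sum_{j<n}\ell_j(ty/n)\,\ell_j(ty'/n),\qquad \ell_j(x)=e^{-x/2}L_j(x),
$$
where $L_j$ is the Laguerre polynomial. We have $|\ell_j|\le1$ on $[0,\infty)$, and $L_j(x/j)\to J_0(2\sqrt x)$ locally uniformly [28]. So the kernel is bounded by $t$ and tends to $\int_0^tJ_0(2\sqrt{t'y})J_0(2\sqrt{t'y'})\,dt'$. The Fredholm series for the Laplace functionals then converge by dominated convergence. The substitution $y=k^2$ gives (4.1). ∎

### 4.3 Current and entanglement

We first describe the linear statistics of the Bessel process.

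**Lemma 4.3.** *Let $\phi\in H^1(0,\infty)\cap L^1(0,\infty)$ be real, and put $\Phi_t=\sum_j\phi(k_j)$. Then*
$$
\lim_{t\to\infty}\frac{\mathbb E\Phi_t}{\sqrt t}=\frac2\pi\int_0^\infty\phi(k)\,dk,\qquad 0\le\log\mathbb E\,e^{\Phi_t}-\mathbb E\Phi_t\le C_\phi ,
$$
*with $C_\phi$ independent of $t$.*

*Proof.* The functions $\sqrt xJ_0(x)$ and $\sqrt xJ_1(x)$ are bounded, and $xJ_0(x)^2$ has mean value $1/\pi$. Hence $K_t(k,k)/\sqrt t\to2/\pi$ boundedly, which gives the limit. With $\mathsf r=2\sqrt t$, Lommel's integral gives
$$
K_t(k,k')=\mathsf r\sqrt{kk'}\ \frac{kJ_1(\mathsf rk)J_0(\mathsf rk')-k'J_0(\mathsf rk)J_1(\mathsf rk')}{k^2-k'^2},
$$
so that $|K_t(k,k')|\le C/|k-k'|$.

The lower bound in the lemma is Jensen's inequality. For the upper bound we use the convexity argument of [29]. The operator $K=K_t$ is a projection, since the Hankel transform is unitary. Put $f=e^\phi-1$. Then $KfK$ is trace class and $\mathbb Ee^{\Phi_t}=\det(1+KfK)$.

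Choose $C'$ so that $\log(1+x)+C'x^2$ is convex on the closed range of $f$. Apply Jensen's inequality to each eigenvector of $KfK$ in the range of $K$, and sum. This gives
$$
\log\det(1+KfK)-\operatorname{tr}K\phi K\le C'\operatorname{tr}\big(Kf^2K-(KfK)^2\big)=\frac{C'}2\iint(f(k)-f(k'))^2K(k,k')^2\,dk\,dk' .
$$
The last integral is bounded uniformly in $t$, because $f\in H^1$. ∎

Start the harmonic process from independent geometric occupations, $\mathbb P(m)=(1-\beta)\beta^m$. Take $\beta=\beta_L$ on the left half and $\beta=\beta_R$ on the right half, with $0<\beta_L,\beta_R<1$. Consider the net number of particles that cross the central bond to the right up to time $t$, and put
$$
\omega(z)=1-\frac{(1-\beta_Le^z)(1-\beta_Re^{-z})}{(1-\beta_L)(1-\beta_R)},\qquad \mathcal I=(\log\beta_R,\,-\log\beta_L).
$$

**Theorem 4.4.** *As $N\to\infty$, this current converges in law to a variable $Q_t$. For all $t>0$ and $z\in\mathcal I$,*
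$$
\mathbb E\,e^{zQ_t}=\mathbb E\prod_j\frac1{1-\omega(z)e^{-k_j^2}}=\det\Big(1+\frac{\omega(z)}{e^{k^2}-\omega(z)}\,K_t\Big)_{L^2(0,\infty)} .\tag{4.3}
$$
*As $t\to\infty$, $Q_t/\sqrt t$ satisfies the large deviation principle on $\mathbb R$ with speed $\sqrt t$. The rate function is $q\mapsto\sup_{z\in\mathcal I}\{zq-\Lambda(z)\}$, where*
$$
\Lambda(z)=-\frac1\pi\int_{-\infty}^\infty\log\big(1-\omega(z)e^{-k^2}\big)\,dk .\tag{4.4}
$$

*Proof.* Let $P_t(m,m')$ be the transition probabilities on the segment, and let $\alpha,\alpha'$ be small positive diagonal matrices. Take spinors with one component and put $x_i=|\lambda_i|^2$. By (2.2) and Section 2.3, in multi-index notation,
$$
\sum_{m,m'}\alpha^mP_t(m,m')\frac{x^{m'}}{m'!}=\mathbb E\,e^{\lambda^*U(t)^*\alpha U(t)\lambda}.
$$
Averaging over a Gaussian $\lambda$ with covariance $\alpha'$ gives
$$
\sum_{m,m'}\alpha^mP_t(m,m')\,\alpha'^{\,m'}=\mathbb E\det\big(1-\alpha'U(t)^*\alpha U(t)\big)^{-1}.
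$$
This extends analytically to complex diagonal matrices with $\|\alpha\|\|\alpha'\|<1$.

For imaginary $z$, take $\alpha=(\beta_L,\beta_Re^{-z})$ and $\alpha'=(1,e^z)$ on the two halves. The left side, multiplied by $(1-\beta_L)^N(1-\beta_R)^N$, is the characteristic function of the current. As in the scattering approach to counting statistics [30], the cosine-sine decomposition of $U(t)$ splits the determinant into $N$ determinants of size two. The $j$-th is affine in $T_j$. Evaluating it at $T_j=0$ and $T_j=1$ shows that it equals $(1-\beta_L)(1-\beta_R)(1-\omega T_j)$.

The characteristic function is thus $\mathbb E\prod_j(1-\omega T_j)^{-1}$. For imaginary $z$ we have $\operatorname{Re}\omega\le0$, so the product is a bounded continuous function of $(\sqrt{T_j})\in\ell^2$. Theorem 4.1 gives the convergence in law, and (4.3) for imaginary $z$.

By Lemma 4.3, $\sum_je^{-k_j^2}$ has all exponential moments. The middle term of (4.3) is therefore analytic for $\omega\notin[1,\infty)$. Since $\omega<1$ on $\mathcal I$, the characteristic function continues analytically along $\mathcal I$. Hence the exponential moments are finite there and are given by (4.3).

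Lemma 4.3 with $\phi(k)=-\log(1-\omega e^{-k^2})$ now gives $t^{-1/2}\log\mathbb Ee^{zQ_t}\to\Lambda(z)$ on $\mathcal I$. At both ends of $\mathcal I$ the function $1-\omega$ has a simple zero, and $\int(e^{k^2}-\omega)^{-1}dk\to\infty$ as $\omega\uparrow1$. So $\Lambda'$ maps $\mathcal I$ onto $\mathbb R$. The Gärtner-Ellis argument, using only tilts in $\mathcal I$, gives both large deviation bounds. ∎

Formula (4.4) is the prediction of fluctuating hydrodynamics [16] for this model.

The same points describe the fermion chain started with the left half full and the right half empty. The one-particle density matrix of the right half is $\tau\tau^*$, so Theorem 4.1 gives the whole entanglement spectrum at every time. On the line, the entanglement entropy is
$$
S(t)=\sum_j\mathsf s(e^{-k_j^2}),\qquad \mathsf s(T)=-T\log T-(1-T)\log(1-T).
$$
By Lemma 4.3, $\mathbb ES(t)/\sqrt t\to\frac2\pi\int_0^\infty\mathsf s(e^{-k^2})\,dk$, and every exponential moment of $S(t)-\mathbb ES(t)$ is bounded uniformly in time.

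## 5 Conclusion and outlook

The complete one-loop Hamiltonian of planar $\mathcal N=4$ SYM generates a stochastic flow, with the fermionic oscillators as ghosts. We found the exact law of this flow's stationary matrix between reservoirs, and of its transmission eigenvalues on the line. The SEP, the harmonic process and the noisy fermion chain are different observables of the flow, so one calculation serves for all of them.

Our proof of the conjecture of [5] is limited to one loop. At higher orders the interaction changes the length of the chain, and a stochastic description would have to create and destroy particles. We have also treated only the representation that occurs in SYM, which gives spin $\frac12$ in the $\mathfrak{sl}(2)$ sector. For higher half-integer spin, it is natural to try several spinors per site.

Two questions concern the solutions themselves. When $\Theta_R-\Theta_L$ is space-like, Corollary 3.3 still gives the steady state, but the polygon (3.6) is not available and we have not computed the free energy. It would also be interesting to know whether the sine statistics of Corollary 3.6 persist for the Brownian noise of the quantum SEP.

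## A Matrix integrals and limits

### A.1 Proof of Lemma 3.2

Let $Y>0$ have size $n$. Let $\beta\in\mathbb C^n$ have one coordinate equal to $\sqrt r>0$ and the others equal to $\beta'\in\mathbb C^{n-1}$. Let $Y'$ be $Y$ without the distinguished coordinate. Integrating first over $\beta'$ gives, for $c>0$,
$$
\int e^{-\beta^*Y\beta}\,r^{c-1}\,dr\,d\beta'=\pi^{n-1}\Gamma(c)\,\frac{(\det Y')^{c-1}}{(\det Y)^c}.\tag{A.1}
$$
On positive matrices put $\mathcal R_N^a(dX)=\det(X)^{a-1}\prod_{k<N}\Delta_k(X)^{-1}dX$. By (3.2) and $dG=\det(1+X)^{-2N}dX$, the measure (3.1) becomes
$$
\mathcal Z^{-1}\det(1+X)^{-(a+b+N-1)}\,\mathcal R_N^a(dX).\tag{A.2}
$$
Splitting off the first site, we have
$$
X=\begin{pmatrix}x&\sqrt x\,v^*\\ \sqrt x\,v&vv^*+X_1\end{pmatrix},\qquad \mathcal R_N^a(dX)=x^{a-1}dx\,dv\,\mathcal R_{N-1}^a(dX_1).\tag{A.3}
$$
By iteration, $\mathcal R_N^a$ is the image under $X=WW^*$ of the measure $\prod_kW_{kk}^{2a-2}d(W_{kk}^2)\prod_{i>j}d^2W_{ij}$ on lower triangular matrices with positive diagonal.

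**(a)** For fixed $W_b$, the substitution $W_a=W_bW$ multiplies this measure by $\prod_i(W_b)_{ii}^{2(a+i-1)}$. The Gaussian weight of the pair becomes $\exp(-\operatorname{tr}W_b(1+X)W_b^*)$. By (A.1), integrating over row $i$ of $W_b$ gives
$$
\pi^{i-1}\Gamma(a+b+i-1)\,\frac{\Delta_{i-1}(1+X)^{a+b+i-2}}{\Delta_i(1+X)^{a+b+i-1}} .
$$
The product over $i$ telescopes. Dividing by the normalization $\pi^{N(N-1)}\Gamma(a)^N\Gamma(b)^N$ of the pair gives (A.2).

**(b)** Let $G'$ be $G$ without its first site, and put $X'=G'(1-G')^{-1}$. Then $1+X'$ is a Schur complement of $1+X$. In the coordinates (A.3),
$$
X'=X_1+ww^*,\qquad w=\frac v{\sqrt{1+x}},\qquad \det(1+X)=(1+x)\det(1+X').
$$
Thus (A.2) is proportional to
$$
x^{a-1}(1+x)^{-a-b}dx\ \cdot\ \det(1+X')^{-(a+b+N-1)}\,dw\,\mathcal R_{N-1}^a(dX_1).
$$
Apply (A.1) to the columns of $W$. It shows that raising $a$ by one multiplies the Laplace transform $\int e^{-\operatorname{tr}YX}\mathcal R_n^a(dX)$ by $a^n/\det Y$. Since $\int e^{-w^*Yw}dw=\pi^n/\det Y$, the image of $dw\,\mathcal R^a_{N-1}(dX_1)$ under $X_1+ww^*$ is proportional to $\mathcal R_{N-1}^{a+1}$.

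Hence $G'$ has law $\mu_{N-1}^{a+1,b}$. The reflection of Section 3.2.2 deals with the last site, and iteration completes the proof. ∎

### A.2 Proof of Corollary 3.5

By (3.6), the expectation equals $\mathbb E\exp\sum_i\phi(i/N,\Theta_i)$, with $\phi(x,\Theta)=-\log\det(1-H(x)\Theta)$. For $\Theta_L\le\Theta\le\Theta_R$, this function is continuous, and Lipschitz in $\Theta$ uniformly in $x$. An increasing path has total variation at most $\operatorname{tr}\delta\Theta$.

Cut the $N+1$ increments into $m$ blocks of sizes $n_l=(N+1)/m+O(1)$. Replace $\phi$ in each block by its value at the end of the block. The error per site is at most $\epsilon_m+o(1)$ as $N\to\infty$, uniformly over paths, where $\epsilon_m\to0$ as $m\to\infty$. The same bound holds for $\int\phi(x,\Theta(x))\,dx$.

The block increments $Y_l$ of $[P_i]$ are independent Wishart matrices normalized by their sum. They have the matrix Dirichlet density, proportional to $\prod_l(\det Y_l)^{n_l-2}$ on $\{Y_l>0,\ \sum_lY_l=1\}$. The function $\sum_l\log\det Y_l$ is largest at $Y_l=1/m$. By Laplace's method, the limit for the block approximation is
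$$
\max_Y\ \frac1m\sum_{l=1}^m\Big[\phi\Big(\frac lm,\ \Theta_L+\delta\Theta^{1/2}(Y_1+\dots+Y_l)\,\delta\Theta^{1/2}\Big)+\log\det(mY_l)\Big].
$$
By concavity of $\log\det$, the piecewise linear path maximizes $\int\log\det\Theta'$ for given block increments. So this maximum is within $\epsilon_m$ of the supremum in the statement. Let $m\to\infty$. ∎

### A.3 The kernel of Corollary 3.6

Let $w(\varepsilon)$ be the probability density proportional to $g^{a+l}(1-g)^{b+r}$. Since $g'=g(1-g)$, the functions $g^jw$ and $q_j=(-1)^jw^{(j)}$, for $j<n$, span the same space. Define polynomials $p_j$ by
$$
\sum_jp_j(y)z^j=e^{yz}\Big/\int e^{xz}w(x)\,dx .
$$
Integration by parts gives $\int p_iq_j=\delta_{ij}$. So (3.8) is a biorthogonal ensemble [31], with kernel $K(x,y)=\sum_{j<n}q_j(x)p_j(y)$.

For the whole chain with $a=b=1$, we have $\int e^{xz}w\,dx=\pi z/\sin\pi z$ and $w(x)=-\sum_{\nu\text{ odd}}(x+i\pi\nu)^{-2}$. With $\zeta_x=x+i\pi$, this gives
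$$
K(x,y)=-\frac1\pi\sum_{m=1}^N\operatorname{Im}(\zeta_y^m)\sum_{\nu\text{ odd}}(x+i\pi\nu)^{-m-1}.
$$
Let $x,y$ be bounded, with $x-y=O(1/N)$. The terms with $|\nu|\ge3$ decay geometrically in $m$ and contribute $O(1)$. The terms with $\nu=\pm1$ give two geometric sums, with ratios $\zeta_y/\zeta_x$ and $\zeta_y/\bar\zeta_x$. The second ratio has modulus $1+O(1/N)$ and stays away from $1$, so its sum is $O(1)$. Therefore
$$
K(x,y)=-\frac1\pi\operatorname{Im}\Big[\frac1{\zeta_x}\sum_{m=1}^N\Big(\frac{\zeta_y}{\zeta_x}\Big)^m\Big]+O(1).
$$
In particular $K(x,x)=N/(x^2+\pi^2)+O(1)$. With $\delta=(\varepsilon^2+\pi^2)/N$, a Riemann sum gives
$$
\delta\,K(\varepsilon+\delta x,\ \varepsilon+\delta y)\ \longrightarrow\ e^{\varepsilon(y-x)}\,\frac{\sin\pi(y-x)}{\pi(y-x)},
$$
locally uniformly in $x,y$. The exponential factor cancels in all correlation determinants. ∎
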